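\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Lem}{Lemma}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}
\def\C{\mathbb C}\def\R{\mathbb R}\def\E{\mathbb E}
\def\cN{\mathcal N}\def\NT{\mathcal N_{\triangle}}
\def\clS{\mathscr S_{n,m}}\def\e{\varepsilon}\def\iu{\mathrm i}
\def\T{\mathbf T}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\res}{res}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\begin{document}
\title{Linear bounds for oscillation of solutions of Fuchsian systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a Fuchsian system of rank $n$ with $m$ singular points at mutual
distances at least $\delta$, whose residues have real spectra and total norm
$M$. We prove that a linear combination of components of a solution has
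$O(n^3m+n^4M+nM\log(2/\delta))$ zeros in any triangle free of singular points.
The dependence on $m$, $M$ and $\delta$ is optimal, and so is the term $n^3m$
when $m\ge n$. It follows that the exponent $2^{O(n^2m)}$ in the theorem of
Binyamini and Yakovenko can be replaced by $O(1+\log n/\log m)$, which is its
true order.

The same method gives a polynomial bound in the infinitesimal Hilbert 16th
problem: Abelian integrals of degree $n$ have $O(n^{12})$ isolated zeros,
uniformly in the Hamiltonian. The previous bound was double exponential.
\end{abstract}
\maketitle

\section{Zeros of solutions of Fuchsian systems and the infinitesimal
Hilbert 16th problem}

\subsection{Fuchsian systems and their counting functions}
Let $\Sigma=\{\tau_1,\dots,\tau_m\}\subset\C P^1$, $m\ge2$. In an affine chart
with $\infty\notin\Sigma$, a Fuchsian system of rank $n$ with poles in $\Sigma$
has the form
\begin{equation}\label{sys}
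 dx=\Omega x,\qquad \Omega=A(t)\,dt,\qquad
 A(t)=\sum_{j=1}^m\frac{A_j}{t-\tau_j},\qquad\sum_{j=1}^m A_j=0 .
\end{equation}
We count zeros of \emph{combinations} $y=c_1x_1+\dots+c_nx_n\not\equiv0$ of the
components of solutions. Non-real eigenvalues of a residue $A_j$ may make zeros
accumulate at $\tau_j$, so we work in the class $\clS$ of systems whose residues
have real spectra. Put
\[
 M=\sum_j\|A_j\|,\qquad \delta=\min_{i\ne j}\dist(\tau_i,\tau_j),
\]
with the operator norm and the Fubini--Study distance. Throughout, $C,c>0$ and
the constants in $O(\cdot)$ are absolute, except in descriptions of the
asymptotic behavior of one fixed function.

Combinations are multivalued, so zeros are counted in simply connected domains.
A \emph{triangle} is a simply connected domain in $\C P^1$ whose boundary
consists of at most three circular arcs; segments and full circles are allowed.
Let $\NT(\Omega)$ be the supremum of the number of zeros, with multiplicities,
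of a combination in a triangle disjoint from $\Sigma$. The boundary of the
triangle may pass through singular points.

The counting function $\cN(\Omega)$ of \cite{BY} is obtained by covering
$\C P^1\setminus\Sigma$ with finitely many simply connected polygonal domains,
adding the maximal numbers of zeros in these domains, and minimizing over
coverings. We have
\begin{equation}\label{cover}
 \cN\le 3m\,\NT .
\end{equation}
Indeed, send one singular point to infinity and draw lines in three generic
directions through the others. The resulting strips and half-planes, at most
$3m$ in number, cover $\C\setminus\Sigma$.

\subsection{Linear bounds}
The main theorem of Binyamini and Yakovenko \cite{BY} states that on $\clS$
\begin{equation}\label{old}
 \cN\le R_\flat^{\,\nu},\qquad \nu\le2^{O(n^2m)},\qquad
 R_\flat=2+\sum_{i\ne j}\dist^{-1}(\tau_i,\tau_j)+\sum_j|A_j| ,
\end{equation}
where $|\cdot|$ is the Euclidean norm. We know of no later improvement valid on
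the whole class. Our principal result is the following.

\begin{Thm}\label{main}
For every $\Omega\in\clS$,
\[
 \NT(\Omega)\le C\Bigl(n^3m+n^4M+nM\log\frac2\delta\Bigr).
\]
\end{Thm}

This settles the order of the best exponent in \eqref{old}.

\begin{Cor}\label{exponent}
On $\clS$ one has $\cN\le Cn^4m\,R_\flat\log R_\flat$. For all $n,m\ge2$, the
least exponent $\nu_{n,m}$ such that $\cN\le R_\flat^{\,\nu_{n,m}}$ on $\clS$
satisfies
\[
 c\Bigl(1+\frac{\log n}{\log m}\Bigr)\le\nu_{n,m}\le
 C\Bigl(1+\frac{\log n}{\log m}\Bigr).
\]
\end{Cor}

Theorem~\ref{main} is also sharp in the finer parameters.

\begin{Thm}\label{lower}
In both statements below, systems have rank $n$, at most $m$ singular points,
and residues with real spectra.
\begin{enumerate}
\item[(a)] Let $n\ge2$, $m\ge4$, $M>0$ and $0<\delta\le c/\sqrt m$. There is a
system with residues of total norm at most $M$, singular points at mutual
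distances at least $\delta$, and $\NT\ge c\,(m+M\log(2/\delta))$.
\item[(b)] Let $n,m\ge C$. There are systems with arbitrarily small
$M\log(2/\delta)$ and $\NT\ge c\,n^2m\min(n,m)$.
\end{enumerate}
\end{Thm}

Thus for fixed $n$ the maximal number of zeros has the exact order
$m+M\log(2/\delta)$, and for $m\ge n$ the term $n^3m$ cannot be reduced. We do
not determine the right powers of $n$ in the terms containing $M$, nor do we
close the gap between $n^2m^2$ and $n^3m$ when $m$ is much smaller than $n$.

\subsection{Application to the infinitesimal Hilbert 16th problem}
Let $H\in\R[x,y]$, and let $\omega$ be a real polynomial 1-form. An \emph{oval}
is a compact component of a level set of $H$ on which $dH\ne0$. Ovals form
continuous families, the \emph{period annuli}. On each of them the Abelian
integral $I(t)=\oint\omega$ is an analytic function of the level $t$.

\begin{Thm}\label{abel}
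If $\deg H\le n+1$ and the coefficients of $\omega$ have degree at most $d$,
then the total number of isolated zeros of $I$ on all period annuli, counted
with multiplicities, is at most $C(n^{12}+n^9d)$.
\end{Thm}

No genericity is assumed. The bound derived in \cite{BY} depends on $H$. The
best uniform bounds known to us are $2^{2^{\mathrm{Poly}(n)}}$ for $d=n$, by
Binyamini, Novikov and Yakovenko \cite{BNY}, and the bound of Binyamini and Dor
\cite{BD}, which is linear in $d$ with coefficients that are iterated
exponentials in $n$. We make no claim that the exponent $12$ is optimal.

\subsection{Earlier work and the method}
Following Grigoriev \cite{Gri}, the papers \cite{BY,BNY} pass to a scalar
equation and bound its coefficients by quantifier elimination. This step is the
source of the double exponential.

We use instead the Frobenius factorization of the scalar equation through
Wronskians, and Voorhoeve's complex Rolle inequality \cite{V}. Counting zeros by
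Wronskians is a classical idea \cite{VP}. It was applied to Abelian integrals in
\cite{NY95}, and it gives polynomial bounds when the Wronskians are essentially
algebraic \cite{BCN,BKLNZ}. Its relation to Frenet curvatures and to growth
indices is described in \cite{KY,NY}.

Our Wronskians are transcendental, and a given one may be extremely small. The
new point is to take a \emph{random} basis of solutions. The Wronskians then
behave like the associated curves $F\wedge F'\wedge\dots\wedge F^{(k-1)}$ of
Weyl and Ahlfors. These are controlled by degrees alone, however small they are.
Near singular points we use an averaged form of Petrov's trick, in the version
of \cite{RY,BY}. For Abelian integrals the Hodge metric takes over the role of
the bound on the residues.

\section{On the sharpness of the bounds}

\subsection{The optimal exponent}
We deduce Corollary~\ref{exponent} from Theorem~\ref{main}. Each of $m$, $M$ and
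$1/\delta$ is at most $R_\flat$, so \eqref{cover} gives the first assertion.
Hence $\cN\le Cn^4R_\flat^3$, and the upper bound for $\nu_{n,m}$ follows from
$R_\flat\ge m$.

For the lower bound, let $\tau_j$ be the $m$th roots of unity, and fix nonzero
integers $k_j$ with zero sum. If $A_j=Nk_j\operatorname{diag}(1,0,\dots,0)$,
then the rational function $\prod(t-\tau_j)^{Nk_j}-w$ is a combination. For
generic $w$ it has at least $N$ zeros. Letting $N\to\infty$ gives
$\nu_{n,m}\ge1$.

If $A_j=\e k_jJ$, with $J$ a nilpotent Jordan block and $\e$ small, then
$R_\flat\le Cm^3$. Every polynomial of degree less than $n$ in
$\sum k_j\log(t-\tau_j)$ is a combination, so $\cN\ge n-1$. This gives
$\nu_{n,m}\ge\log(n-1)/\log(Cm^3)$.\qed

\subsection{Many poles and colliding poles}
We prove Theorem~\ref{lower}(a). It suffices to take $n=2$. Choose $m$ points at
mutual distances at least $\delta$. The functions
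$w+\sum\e_j\log(t-\tau_j)$ with $\sum\e_j=0$ form a space of dimension $m$, so
one of them has $m-1$ zeros in a small disk. It is a combination for a system
with nilpotent residues, which may be scaled to be as small as we wish.

Next, rescale \cite[Example 3]{BY}. With $\e=\tan\delta\le\frac12$, consider
\[
 x_1'=\frac M{4t}\,x_2,\qquad
 x_2'=-\frac M4\Bigl(\frac1{t+\e}-\frac1{t+1/\e}\Bigr)x_1 .
\]
On $[\e,1/\e]$ a real solution turns monotonically with angular speed at least
$cM/t$. So $x_1$ has at least $cM\log(1/\e)-1$ zeros in the right half-plane.
The better of the two examples proves (a).\qed

\subsection{Dependence on the rank}
We prove Theorem~\ref{lower}(b), using a Nikishin system \cite{Nik} on shrinking
intervals. Put
\[
 q=\lfloor n/2\rfloor,\quad g=\lfloor(m-2)/3\rfloor,\quad
 r=\min(g,\lfloor q/8\rfloor)\ge2,\quad N=q^2g,\quad d=q(2r+g).
\]
Let $a_k\in\{1,\dots,r\}$ be congruent to $k$ modulo $r$, and let
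$\Delta_k=[a_k-\e,a_k+\e]$. Starting from the standard basis $e_k$ of $\C^q$,
define the columns of a unipotent matrix $X$ by
\[
 X_q=e_q,\qquad X_k(t)=e_k+\int_{\Delta_k}\frac{X_{k+1}(v)\,dv}{t-v}.
\]
Near $\Delta_k$, the column $X_k$ differs by a holomorphic term from
$X_{k+1}\log\frac{t-a_k+\e}{t-a_k-\e}$. Hence $x'=Ax$, with $A=X'X^{-1}$, is a
Fuchsian system whose poles are the $2r$ endpoints. Adjoin to it the equations
\[
 u_i'=\frac{u_{i+1}}t+b_i(t)x,\qquad b_i=\sum_{j=1}^g\frac{\beta_{ij}}{t+j},
 \qquad i=1,\dots,q,\quad u_{q+1}=0,
\]
where the $\beta_{ij}\in\C^q$ are row vectors. We get a Fuchsian system of rank
$2q\le n$ with at most $m$ singular points, all in $\R\cup\{\infty\}$. Its
residues are simultaneously strictly triangular, so a diagonal conjugation makes
$M$ arbitrarily small without changing the combinations.

Let $\vartheta=t\,d/dt$. Then
$\vartheta^qu_1=\sum_i\vartheta^{q-i}(tb_ix)=\xi x$ for a rational row vector
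$\xi$. If $Q$ is the monic polynomial whose roots are the endpoints and the
points $-j$, then $P=Q^q\xi$ is a polynomial of degree at most $d$. The leading
polar terms at the points $-j$ show that $\beta\mapsto P$ is injective. As there
are $N$ parameters, we can choose $P\ne0$ so that $PX_1$ vanishes to order $N-1$
at $t=\iu$. The functions $\phi_k=PX_k$, with $\phi_{q+1}=0$, satisfy
\[
 \phi_k(t)=p_k(t)+\int_{\Delta_k}\frac{\phi_{k+1}(v)\,dv}{t-v},\qquad
 p_k\in\C[t],\quad\deg p_k\le d .
\]
Moreover $\phi_1\not\equiv0$, since otherwise all $\phi_k$ would vanish.

Let $\e\to0$ along a suitable sequence. We claim that each nonzero $\phi_k$,
multiplied by a constant $c_k(\e)$, converges on $\C\setminus\{a_k\}$ to a
nonzero rational function $R_k=O(t^d)$, and that the order $K_k$ of its pole at
$a_k$ is at most $\operatorname{ord}_{a_k}R_{k+1}+1$. If $\phi_{k+1}\equiv0$,
then $\phi_k$ is a polynomial and $K_k=0$.

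The proof is by descending induction. Let $p=\operatorname{ord}_{a_k}R_{k+1}$.
By Weierstrass preparation, $\phi_{k+1}(a_k+\e v)$ converges after normalization
to a nonzero polynomial $h(v)$ of degree at most $p$. Up to a common factor, the
coefficient of $(t-a_k)^{-j-1}$ in the Laurent series of $\phi_k$ is therefore
$\e^j\bigl(\int_{-1}^1h(v)v^j\,dv+o(1)\bigr)$, uniformly in $j$. One of these
integrals with $j\le p$ is nonzero. So the terms with $j>p$ disappear in the
limit, which proves the claim.

The function $R_k$ has at most $K_k+d$ zeros. Hence $K_1\ge N-1-d$, and
$K_{k+1}\ge K_k-d-1$ as long as $K_k>0$. Since $r(d+1)\le N/2$, we obtain
$K_k\ge N/2$ for all $k\le r$.

Take $x=\sum_{k\le r}c_kX_k$, and take $u_1$ vanishing to order $q$ at $\iu$. In
the upper half-plane $u_1$ converges to a solution $U$ of
$\vartheta^qU=(\lim Q)^{-q}\sum_{k\le r}R_k$. Near each point $k=1,\dots,r$ we
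have $U\sim\mathrm{const}\cdot(t-k)^{-K_k-q}$. For large $w$, the equation $U=w$
thus has at least $N/5$ roots in the upper half-plane near each of these points.
By Hurwitz's theorem, the combination $u_1-w$ has at least $rN/5$ zeros there
when $\e$ is small.\qed

\section{From systems to Wronskians with a degree control}

\subsection{Variation of argument and the Frobenius factorization}
By an \emph{arc} we mean a circular arc or a segment. For a meromorphic function
$f\not\equiv0$ put $\Var_\gamma f=\int_\gamma|\Im(df/f)|$. The integrand is
bounded even at zeros and poles of $f$ on $\gamma$. By Fatou's lemma,
$\Var_\gamma f$ is lower semicontinuous in $\gamma$, so upper bounds need only
be proved for generically displaced arcs. We use the argument principle in the
form $2\pi\#\{\text{interior zeros}\}\le\oint\Im(df/f)$, which remains valid
when there are zeros on the boundary.

If $f$ has no zeros or poles on $\gamma$, then
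\begin{equation}\label{crofton}
 \Var_\gamma f=\int_0^\pi\#\{t\in\gamma:\Re(e^{\iu\theta}f(t))=0\}\,d\theta .
\end{equation}
If also $f'\ne0$ on $\gamma$, Rolle's theorem yields Voorhoeve's inequality
\begin{equation}\label{rolle}
 \Var_\gamma f\le\Var_\gamma f'+3\pi ;
\end{equation}
here $2\pi$ accounts for the turning of the tangent.

Let $f_1,\dots,f_\ell$ be a basis of a space $V$ of holomorphic functions. Let
$W_k=W(f_1,\dots,f_k)$ be the Wronskians, with $W_0=1$, and put
$g_k=W_k/W_{k-1}$ and $\varphi_k=g_k'/g_k$. For $y\in V$, the functions
$Y_k=W(f_1,\dots,f_{k-1},y)/W_{k-1}$ satisfy the classical relations
\begin{equation}\label{frob}
 Y_1=y,\qquad Y_k'=\varphi_kY_k+Y_{k+1},\qquad Y_{\ell+1}=0 .
\end{equation}
Thus $(Y_k/g_k)'=Y_{k+1}/g_k$. Applying \eqref{rolle} repeatedly, we find that
for every nonzero $y\in V$ and every arc avoiding the zeros of the $W_k$,
\begin{equation}\label{chain}
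 \Var_\gamma y\le3\pi\ell+2\sum_{k=1}^\ell\int_\gamma|\Im(\varphi_k\,dt)| .
\end{equation}

\subsection{Variation of argument of solutions along arcs}
Consider a system $x'=Ax$ with $A=P/Q$, where the matrix polynomial $P$ and the
scalar polynomial $Q$ have degrees at most $m$, $m\ge1$. Fix a constant row
vector $\xi_0\ne0$ and put
\[
 \xi_{k+1}=\xi_k'+\xi_kA,\qquad \Xi_k=\xi_0\wedge\dots\wedge\xi_{k-1}.
\]
Then $(\xi_0x)^{(k)}=\xi_kx$. The space $V$ of the functions $\xi_0x$ has
dimension $\ell=\max\{k:\Xi_k\not\equiv0\}$. By induction, $Q^k\xi_k$ is a
polynomial of degree at most $km$.

For $k\le\ell$, let $p_k$ be the pairing of $\Xi_k$ with a standard complex
Gaussian vector of $\Lambda^k\C^n$. This random rational function has at most
$k^2m$ zeros and poles, and
\begin{equation}\label{logp}
 \E\log|p_k(t)|=\log|\Xi_k(t)|+\mathrm{const}.
\end{equation}

\begin{Lem}\label{arcs}
Let $\gamma$ be a union of $N$ non-overlapping arcs of one circle or line, free
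of poles of $A$. On each of them choose a nonzero $y\in V$. Then
\[
 \Var_\gamma y\le C\Bigl(n^3m+nN+n\int_\gamma\|A\|\,|dt|\Bigr).
\]
\end{Lem}

\begin{proof}
We may assume that $\Xi_\ell\ne0$ on $\gamma$. Cut $\gamma$ into at most
$N+\int_\gamma\|A\|\,|dt|$ pieces, on each of which $\int\|A\|\,|dt|\le1$. On
one piece take a fundamental matrix $X$ with $\|X^{\pm1}\|\le e$. Put
$f_i=\xi_0Xv_i$, where $v_1,\dots,v_\ell$ are independent standard Gaussian
vectors. Almost surely no $W_k$ vanishes on the piece.

Fix $t$, and let $e_1,\dots,e_\ell$ be the orthonormalization of
$\xi_0(t),\dots,\xi_{\ell-1}(t)$. Write $\Xi_k'=a_k\Xi_k+\Xi_k^\perp$, with
$\Xi_k^\perp$ orthogonal to $\Xi_k$, and put $b_k=|\Xi_k^\perp|/|\Xi_k|$. The
Wronskian $W_k$ is the value of $\Xi_k$ on $Xv_1\wedge\dots\wedge Xv_k$. Its
derivative is the value of
\[
 \xi_0\wedge\dots\wedge\xi_{k-2}\wedge\xi_k=\Xi_k'+\Xi_kA,
\]
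where $A$ acts as a derivation. The left side is a linear combination of
$e_1\wedge\dots\wedge e_k$ and $e_1\wedge\dots\wedge e_{k-1}\wedge e_{k+1}$.
Computing the two coefficients from the right side gives
\begin{equation}\label{logder}
 \frac{W_k'}{W_k}=a_k+\sum_{i\le k}\langle e_iA,e_i\rangle+\kappa_k\zeta_k,
 \qquad|\kappa_k|\le b_k+\|A\|,\qquad\zeta_k=\frac{e_{k+1}Xv}{e_kXv}.
\end{equation}
The last term is absent for $k=\ell$. Here $v=\sum_{i\le k}w_iv_i$, with
$|w|=1$, is chosen to lie in $K=\bigcap_{i<k}\ker(e_iX)$.

The vector $w$ depends only on the components of the $v_i$ orthogonal to $K$, so
$v$ is a standard Gaussian vector in $K$. The functionals $e_kX$ and $e_{k+1}X$
on $K$ have norms in $[1/e,e]$. The ratio $\zeta$ of two independent standard
complex Gaussians has $\E|\zeta|=\pi/2$, and hence $\E|\zeta_k|\le C$. In
$\varphi_k$ the sums in \eqref{logder} cancel up to a single term. Therefore
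\[
 \E\sum_k|\Im(\varphi_k\,dt)|\le
 C\sum_k\bigl(|\Im(a_k\,dt)|+b_k|dt|\bigr)+Cn\|A\|\,|dt| .
\]

On the other hand, $p_k'/p_k$ is distributed as $a_k+b_k\zeta$, and $\zeta$ is
rotation invariant. This gives
$|\Im(a_k\,dt)|+b_k|dt|\le C\,\E|\Im(dp_k/p_k)|$. Take expectations in
\eqref{chain} and sum over the pieces:
\[
 \Var_\gamma y\le Cn\Bigl(N+\int_\gamma\|A\|\,|dt|\Bigr)
 +C\sum_k\E\Var_\gamma p_k .
\]
Each zero or pole of $p_k$ contributes at most $2\pi$ along the whole circle. So
$\Var_\gamma p_k\le2\pi k^2m$, and the lemma follows.
\end{proof}

\begin{Rem}
Lemma~\ref{arcs} needs neither Fuchsian singularities nor real spectra. Some
bound on the degree is necessary, by Novikov's example \cite{Nov}.
\end{Rem}

\subsection{Spaces of functions on a disk}
The next lemma involves no differential system at all.

\begin{Lem}\label{disk}
Let $F$ be a holomorphic vector function near $\{|z|\le5\}$, whose components
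span a space $V$ of dimension $\ell\ge1$. Put
$F_k=F\wedge F'\wedge\dots\wedge F^{(k-1)}$, and let
\[
 B\ge\ell^2+\sum_{k=1}^\ell
 \log\frac{\max_{|z|\le5}|F_k|}{\max_{|z|\le1}|F_k|}.
\]
Equip $V$ with the $L^2$-norm on the unit disk. Then the following hold for
every nonzero $y\in V$.
\begin{enumerate}
\item[(a)] $\Var_\gamma y\le CB$ for every arc $\gamma\subset\{|z|\le3\}$.
\item[(b)] $\max_{|z|\le2}|y|\le e^{CB}\|y\|$, and
$\int_\gamma\bigl|\log|y|-\log\|y\|\bigr|\,|dz|\le CB$ for every segment
$\gamma\subset\{|z|\le2\}$.
\item[(c)] If $W$ is the Wronskian of an orthonormal basis of $V$, then
$\int_\gamma\bigl|\log|W|\bigr|\,|dz|\le C\ell B$ for every such segment.
\end{enumerate}
\end{Lem}

\begin{proof}
(a) Let $f_1,\dots,f_\ell$ be independent standard Gaussian combinations of the
components of $F$. Then $|W_k(z)|^2$ is distributed as $|F_k(z)|^2$ times a
product of independent Gamma variables with means $1,\dots,k$. Thus
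\[
 \E|W_k(z)|^2=k!\,|F_k(z)|^2,\qquad
 \E\log|W_k(z)|^2\ge\log\bigl(k!\,|F_k(z)|^2\bigr)-k .
\]
By the first formula and the sub-mean inequality,
$\E\max_{|z|\le4}|W_k|^2\le Ck!\max_{|z|\le5}|F_k|^2$. Apply the second formula
at a point of the unit disk where $|F_k|$ is maximal. It follows that there is a
basis for which
\[
 \sum_k\beta_k\le CB,\qquad
 \beta_k=\log\frac{\max_{|z|\le4}|W_k|}{\max_{|z|\le1}|W_k|}.
\]
By Jensen's formula and the Borel--Carath\'eodory inequality, on $\{|z|\le3\}$
we have $W_k'/W_k=\sum_\nu(z-z_\nu)^{-1}+O(\beta_k)$, with $O(\beta_k)$ terms in
the sum. Now \eqref{chain} gives (a). We also get
\begin{equation}\label{area}
 \iint_{|z|<3}\sum_k|W_k'/W_k|\le CB .
\end{equation}

(b) Integrating (a) over horizontal and vertical chords gives
$\iint_{|z|<3}|y'/y|\le CB$. Let $\bar u$ be the mean of $u=\log|y|$ over
$\{|z|<3\}$. The Poincar\'e inequality, subharmonicity and the $W^{1,1}$ trace
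inequality give, respectively,
\begin{equation}\label{trace}
 \iint_{|z|<3}|u-\bar u|\le CB,\qquad\max_{|z|\le2}u\le\bar u+CB,\qquad
 \int_\gamma|u-\bar u|\,|dz|\le CB .
\end{equation}
The first two imply $\log\|y\|=\bar u+O(B)$, and (b) follows.

(c) By \eqref{area}, the inequalities \eqref{trace} also hold for $u=\log|W|$.
It is therefore enough to show that $|W|\le e^{C\ell B}$ on the unit disk and
that $|W|\ge e^{-C\ell B}$ at some point of it. The upper bound follows from (b)
and Cauchy's estimates, since $B\ge\ell^2$.

For the lower bound, use \eqref{area} to choose a segment $\gamma_0$ of length
one in the unit disk with $\int_{\gamma_0}\sum_k|\varphi_k|\,|dz|\le CB$. Fix
$z_0\in\gamma_0$. Let $h_i\in V$ be the function with $Y_i(z_0)=1$ and
$Y_k(z_0)=0$ for $k\ne i$. Since $Y_k$ equals $y^{(k-1)}$ plus terms of lower
order, $W(h_1,\dots,h_\ell)(z_0)=1$. By \eqref{frob} and Gronwall's inequality,
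$|h_i|\le e^{CB}$ on $\gamma_0$. Then $\|h_i\|\le e^{CB}$ by (b), and Hadamard's
inequality gives $1\le e^{C\ell B}|W(z_0)|$.
\end{proof}

\section{Counting zeros near singular points}

\subsection{Variation of argument across annuli}
We work in a logarithmic chart $s$, where the monodromy is
$(\T f)(s)=f(s+2\pi\iu)$. For $f\not\equiv0$ holomorphic in a vertical strip,
put
\[
 \mu_f(\sigma)=\int_{-\pi}^\pi
 \log\max\bigl(|f(\sigma+\iu v)|,|f(\sigma-\iu v)|\bigr)\,dv .
\]
This function is locally absolutely continuous. By the Cauchy--Riemann
equations,
\begin{equation}\label{muprime}
 |\mu_f'(\sigma)|\le2\Var_{[\sigma-\pi\iu,\,\sigma+\pi\iu]}f
 \qquad\text{for almost all }\sigma .
\end{equation}

Let $V$ be a $\T$-invariant space of such functions, of dimension $\ell$. Write
the eigenvalues of $\T$ as $e^{2\pi\iu\lambda_k}$ with
$|\Re\lambda_k|\le\frac12$. Put $Df(s)=f(s+\pi\iu)-f(s-\pi\iu)$, and for a
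nonzero $y\in V$ define
\[
 y_1=y,\qquad y_{k+1}=e^{\lambda_ks}D(e^{-\lambda_ks}y_k),\qquad
 \mu=\sum_{y_k\not\equiv0}\mu_{e^{-\lambda_ks}y_k}.
\]
Up to a constant factor and a vertical translation, $y_{k+1}$ is
$(\T-e^{2\pi\iu\lambda_k})y_k$. So each $y_k$ is a vertical translate of an
element of $V$, and $y_{\ell+1}=0$.

\begin{Lem}\label{petrov}
Suppose that no nonzero $y_k$ vanishes on the real axis; this holds after a
generic vertical translation. Then for almost all $a<b$,
\[
 \Var_{[a,b]}y\le\pi\ell+2(b-a)\sum_k|\Im\lambda_k|
 +\tfrac12\bigl(\mu'(b)-\mu'(a)\bigr).
\]
\end{Lem}

\begin{proof}
Multiplication by $e^{\pm\lambda s}$ changes $\Var_{[a,b]}$ by at most
$(b-a)|\Im\lambda|$. So it suffices to prove, for $f=e^{-\lambda_ks}y_k$, that
\begin{equation}\label{step}
 \Var_{[a,b]}f\le\Var_{[a,b]}Df+\pi+\tfrac12\bigl(\mu_f'(b)-\mu_f'(a)\bigr),
\end{equation}
where the first term on the right is omitted if $Df\equiv0$.

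Apply the argument principle to
$f_\theta(s)=e^{\iu\theta}f(s)+\overline{e^{\iu\theta}f(\bar s)}$ in the
rectangle $a<\Re s<b$, $|\Im s|<\pi$. The zeros of $\Re(e^{\iu\theta}f)$ on
$(a,b)$ are zeros of $f_\theta$; let $Z_\theta$ be their number. For real
$\sigma$ we have
\[
 \Im f_\theta(\sigma\pm\pi\iu)=\pm\Im\bigl(e^{\iu\theta}Df(\sigma)\bigr).
\]
Each horizontal side therefore contributes at most $\pi(Z_\theta'+1)$, where
$Z_\theta'$ is the number of zeros of the right side on $[a,b]$. It contributes
nothing if $Df\equiv0$. The increment of argument along the vertical segment
$\Re s=\sigma$ is
$J_\theta(\sigma)=\frac d{d\sigma}\int_{-\pi}^\pi\log|f_\theta(\sigma+\iu v)|\,dv$.
Thus
\[
 Z_\theta\le Z_\theta'+1+\frac{J_\theta(b)-J_\theta(a)}{2\pi}.
\]
Integrate over $\theta\in[0,\pi]$. The identity
$\int_0^\pi\log|e^{\iu\theta}\alpha+e^{-\iu\theta}\beta|\,d\theta
=\pi\log\max(|\alpha|,|\beta|)$ gives $\int_0^\pi J_\theta\,d\theta=\pi\mu_f'$
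almost everywhere. Together with \eqref{crofton}, this proves \eqref{step}.
\end{proof}

\subsection{Counting zeros in punctured disks}
Let $\Omega\in\clS$. Comparing areas shows that $\delta\le C/\sqrt m$, and that
we may rotate the sphere so that $|\tau_j|\le C\sqrt m$ for all $j$. In this
chart $|\tau_i-\tau_j|\ge\delta$. Put
\[
 r=e^{-60}\delta/m,\qquad L=10n^3,\qquad D_j=\{|t-\tau_j|\le re^{-L}\}.
\]
Fix $\xi_0$, and let $V$ be the space of the combinations $\xi_0x$.

\begin{Lem}\label{cusp}
There are numbers $Z_j$ with $\sum_jZ_j\le C(n^3m+n^2M)$ and the following
property. Any nonzero branch $y\in V$ has at most $Z_j$ zeros in $D_j$ slit
along a radius, and $\Var_\gamma y\le Z_j$ for any arc
$\gamma\subset\partial D_j$.
\end{Lem}

\begin{proof}
Put $t=\tau_j+re^s$ and $M_j=\|A_j\|+M/m$, so that $\sum_jM_j=2M$. In the chart
$s$, the matrix of the system has norm at most $M_j$ for $\Re s\le50$. The
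eigenvalues of $\T$ have modulus one, because $A_j$ has real spectrum.

\emph{Step 1: local bounds.} Let $\Re s_0\le0$ and $z=(s-s_0)/10$. We apply
Lemma~\ref{disk} to $F=\xi_0X$, where $X$ is the fundamental matrix equal to the
identity at $s_0$. Then
\[
 F_k=\bigl(10(t-\tau_j)\bigr)^{k(k-1)/2}\,\Xi_k\,\Lambda^kX,\qquad
 \|X^{\pm1}\|\le e^{50M_j}\quad\text{for }|z|\le5 .
\]
Put $w_j(\zeta)=\min(1,r/|\zeta-\tau_j|)$. For any $\zeta\in\C$, the maximum of
$\log|t-\zeta|$ over $|z|\le5$ exceeds its mean over $|z|\le1$ by at most
$Cw_j(\zeta)$. For $\zeta\in\Sigma$, its whole oscillation on $|z|\le5$ is at
most $Cw_j(\zeta)$. By \eqref{logp} we may therefore take, independently of
$s_0$,
\[
 B=B_j=C\Bigl(n^3+n^2M_j+\sum_k\E\sum_\zeta w_j(\zeta)\Bigr),
\]
where $\zeta$ runs over the zeros and poles of $p_k$. Since
$\sum_jw_j(\zeta)\le2$ for every $\zeta$,
\begin{equation}\label{sumB}
 \sum_jB_j\le C(n^3m+n^2M).
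\end{equation}
Lemma~\ref{disk}(a) already bounds the variation along $\partial D_j$. Together
with Lemma~\ref{petrov} it would give $O(nB_j)$ zeros. The next two steps remove
the factor $n$.

\emph{Step 2: the full Wronskian.} Let $W$ be the Wronskian of a basis of $V$
with respect to $t$. The space $V$ is invariant under monodromy, so $W'/W$ is
rational with simple poles. Its residues outside $\Sigma$ are positive integers.
Its residue at $\tau_j$ is real and at least $-nM_j-n^2/2$, because
$y=O(|t-\tau_j|^{-M_j})$ in sectors. The sum of all finite residues is at most
zero, because $W$ is holomorphic at infinity. Hence the numbers
\[
 N_j=nM_j+n^2+\sum_{|\zeta-\tau_j|\le r}\res_\zeta\frac{W'}W
\]
are positive, and
\begin{equation}\label{sumN}
 \sum_jN_j\le2nM+n^2m .
\end{equation}
Now take the Wronskian with respect to $z$. By Jensen's formula, the mean of the
logarithm of its modulus over a vertical period has slope at most $N_j$ as a
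function of $\Re s\le0$.

\emph{Step 3: growth of a single function.} Let $\|y\|_{s_0}$ be the norm from
Lemma~\ref{disk} on the disk centered at $s_0$. Part (b) of that lemma gives
$\|\T^{\pm1}\|\le e^{CB_j}$ for the norm $\|\cdot\|_0$. The eigenvalues are
unimodular, so the Schur form of $\T$ gives $\|\T^p\|\le e^{CnB_j}(1+|p|)^n$ for
all integers $p$. Hence
\[
 |y(\iu v)|\le e^{CnB_j}(1+|v|)^n\|y\|_0,\qquad v\in\R .
\]
Solutions of the system also grow at most like $|v|^n$ on the imaginary axis. By
Gronwall's inequality, $y(s)e^{M_js}(L-s)^{-n}$ is then bounded for $\Re s\le0$.
The maximum principle in this half-plane yields
\begin{equation}\label{mono}
 \|y\|_{-L}\le e^{LM_j+CnB_j}\|y\|_0 .
\end{equation}

Choose a basis $f_i$ of $V$ orthogonal for both norms, and put
$\eta_i=\log(\|f_i\|_0/\|f_i\|_{-L})$. Lemma~\ref{disk}(c) and Step~2 give
$\sum_i\eta_i\le LN_j+CnB_j$. By \eqref{mono}, each $\eta_i$ is at least
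$-LM_j-CnB_j$. So
\[
 \max_i\eta_i\le LN_j+nLM_j+Cn^2B_j\le CL(N_j+B_j/n).
\]
By Lemma~\ref{disk}(b), $\mu_y(\sigma)=2\pi\log\|y\|_\sigma+O(B_j)$. We conclude
that
\begin{equation}\label{slope}
 \mu_y(0)-\mu_y(-L)\le CL(N_j+B_j/n)
\end{equation}
for every nonzero $y\in V$. The same proof applies to vertical translates of
$V$.

\emph{Step 4: the count.} Choose two generic horizontal lines, at a distance
between $2\pi$ and $7$, that enclose the slit disk. Apply Lemma~\ref{petrov} on
both lines; here all $\lambda_k$ are real. Let $\mu$ be the sum of the two
corresponding functions, so that it has at most $2n$ terms.

By \eqref{slope}, $\mu'(b)\le C(nN_j+B_j)$ on a set of $b\in(-L,0)$ of positive
measure. As $\sigma\to-\infty$ we have
$\mu(\sigma)\le Cn(M_j+1)|\sigma|+\mathrm{const}$. So $\mu'(a)\ge-Cn(M_j+1)$ on
a set of positive measure in every ray $(-\infty,a_0)$. For such $a$ and $b$,
the variation along the horizontal sides of the rectangle $a\le\Re s\le b$ is at
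most $C(nN_j+B_j)$. Along the vertical sides it is at most $CB_j$, by Step~1.

Apply the argument principle and let $a\to-\infty$. We may take
$Z_j=C(nN_j+B_j)$, and \eqref{sumB} and \eqref{sumN} complete the proof.
\end{proof}

\subsection{Demonstration of Theorem~\ref{main}}
Let $y$ be a combination in a triangle $U$. After a small rotation, the circles
containing the sides of $U$ do not pass through $\infty$. The intersection of
$U$ with a disk $D_j$, slit along a generic radius, has $O(1)$ components. By
Lemma~\ref{cusp}, $y$ has at most $C\sum_jZ_j$ zeros in $U\cap\bigcup_jD_j$.

In $U\setminus\bigcup_jD_j$ we use the argument principle. The boundary consists
of $O(1)$ arcs on each circle $\partial D_j$ and of $O(m)$ arcs on the sides of
$U$, each traversed at most twice. Arcs of the first kind contribute at most
$C\sum_jZ_j$. To those of the second kind we apply Lemma~\ref{arcs}.

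It remains to bound the integral in that lemma. Since $\sum_jA_j=0$,
\[
 \|A(t)\|=\Bigl\|\sum_jA_j\Bigl(\frac1{t-\tau_j}-\frac{\bar t}{1+|t|^2}\Bigr)\Bigr\|
 \le\frac1{1+|t|^2}\sum_j\frac{\|A_j\|}{\dist(t,\tau_j)} .
\]
The part of a circle within spherical distance $u$ of a point has spherical
length $O(u)$. Our arcs stay at spherical distance at least $cre^{-L}/m$ from
$\Sigma$, and $\log m\le C\log(2/\delta)$. So the integral of $\|A\|\,|dt|$ over
them is at most $CM(n^3+\log(2/\delta))$. Adding all contributions proves the
theorem.\qed

\section{Counting zeros of Abelian integrals}

\subsection{Periods of a generic Hamiltonian}
We may assume that $n\ge2$. Call $H\in\C[x,y]$ \emph{generic} if it has degree
$n+1$, a square-free principal homogeneous part, and $m=n^2$ distinct critical
values. Let $\Sigma\subset\C$ be the set of these values. For $t\notin\Sigma$,
the curve $X_t=\{H=t\}$ has a smooth projective closure $\bar X_t$ of genus
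$n(n-1)/2$. A \emph{period} is the integral of $\omega$ over a locally constant
class in $H_1(X_t,\C)$. We use the following standard facts
\cite[\S26]{IY}.
\begin{enumerate}
\item Periods are bounded in sectors at each $\tau\in\Sigma$. They are
holomorphic at $\tau$ if the cycle has zero intersection index with the
vanishing cycle.
\item Periods are $O(|t|^{(d+1)/(n+1)})$ in sectors at infinity.
\item Periods over the kernel of $H_1(X_t,\C)\to H_1(\bar X_t,\C)$ are
polynomials.
\end{enumerate}

Put $p=\lfloor(d+1)/(n+1)\rfloor+1$. By (2) and (3), the $p$th derivative of a
period depends only on the class of the cycle in $H_1(\bar X_t,\C)$. These
derivatives span a monodromy-invariant space $V$ of dimension $\ell\le n^2$.
Together they define a single-valued holomorphic section $F$ of the flat bundle
$E$ with fibers $H^1(\bar X_t,\C)$. Differentiating in flat frames, we obtain
sections $F_k=F\wedge\dots\wedge F^{(k-1)}$ of $\Lambda^kE$.

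\subsection{The Hodge metric}
Let $\rho\,|dt|$ be the hyperbolic metric of curvature $-1$ on
$\C\setminus\Sigma$, and let $h$ be the Hodge metric on $E$. The following is a
standard consequence of the Schwarz lemma for period maps (cf.\ \cite{Grf}). We
include the proof to show that the constants do not depend on the genus.

\begin{Lem}\label{hodge}
Along a path of hyperbolic length $l$, the $h$-norm of a flat section of $E$
changes by a factor of at most $e^{l/2}$. For a nonzero holomorphic section $G$
of $\Lambda^kE$, the function $\log|G|_h+3k\log\rho$ is subharmonic.
\end{Lem}

\begin{proof}
Uniformize $\C\setminus\Sigma$ by the unit disk $\{|w|<1\}$, with a given point
at $w=0$. Take a flat frame that is orthonormal at $0$ and adapted to the
decomposition $H^{1,0}\oplus H^{0,1}$ there. The flat Hermitian form
$\iu\int\alpha\wedge\bar\beta$ has the matrix $J=\operatorname{diag}(1,-1)$. The
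subspace $H^{1,0}$ at $w$ is the graph of a holomorphic matrix $Z(w)$ with
$\|Z\|<1$ and $Z(0)=0$. By the Schwarz lemma, $\|Z(w)\|\le|w|$.

Put $S=\left(\begin{smallmatrix}0&Z^*\\Z&0\end{smallmatrix}\right)$. The
operator $1+S$ maps the Hodge decomposition at $0$ to the one at $w$. Hence
\[
 h=J(1+S)J(1+S)^{-1}=(1-S)(1+S)^{-1}.
\]
The eigenvalues of $h$ lie between $\frac{1-|w|}{1+|w|}$ and
$\frac{1+|w|}{1-|w|}$, which is the first assertion. At $w=0$ we have
$\|\partial_wh\|\le2$ and $\|\partial_w\partial_{\bar w}h\|\le2$. So the
curvature has norm at most $6$ on $E$ and at most $6k$ on $\Lambda^kE$. This
gives $\partial_w\partial_{\bar w}\log|G|_h\ge-3k$ at $0$, while
$\partial_w\partial_{\bar w}\log\rho=1$ there.
\end{proof}

From now on $r(t)$ denotes the Euclidean distance from $t$ to $\Sigma$. An arc
is \emph{short} if it lies in a disk with center $t_0$ and radius $r(t_0)/4$.

\begin{Lem}\label{short}
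For every nonzero $y\in V$ and every short arc $\gamma$, we have
$\Var_\gamma y\le CB$, where $B=n^4(p+n^2)$.
\end{Lem}

\begin{proof}
Let $k\le\ell$. By (1), near $\tau\in\Sigma$ there is a basis of cycles in which
all components of $F$ but one are holomorphic. Cauchy's estimates show that the
components of $F_k$ are $O(|t-\tau|^{1-p-k})$ in sectors. By (2), they decay like
a negative power of $|t|$ in sectors at infinity. By Lemma~\ref{hodge}, the norms
of flat sections grow at most logarithmically in all these sectors. Hence
$|F_k|_h=O(|t-\tau|^{-p-k})$ near $\tau$, and $|F_k|_h$ is bounded near infinity.

Let $Q=\prod_{\tau\in\Sigma}(t-\tau)$. By Lemma~\ref{hodge} and the inequality
$\rho\le2/r$, the function
\[
 u_k=\log|F_k|_h+3k\log\rho+(p+4k)\log|Q|
\]
is subharmonic outside $\Sigma$ and bounded above near $\Sigma$. It therefore
extends subharmonically to $\C$, and
$u_k\le m(p+4k)\log|t|+\mathrm{const}$ near infinity. The maximum of $u_k$ over
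a disk is a convex function of the logarithm of the radius. So this maximum
grows by at most $m(p+4k)\log5$ when the radius is multiplied by $5$.

Put $z=10(t-t_0)/r(t_0)$, and take a flat frame orthonormal at $t_0$. On
$\{|z|\le5\}$ the oscillation of $\log|Q|$ is $O(m)$. That of $\log\rho$ is
$O(1)$, by Koebe's distortion theorem applied to a local inverse of the
uniformization. By Lemma~\ref{hodge}, $\log|F_k|_h$ differs by $O(k)$ from the
logarithm of the Euclidean norm in our frame. Thus the $k$th term of the sum in
Lemma~\ref{disk} is $O(m(p+k))$. Summing over $k\le n^2$ and applying part (a)
of that lemma proves the claim.
\end{proof}

\subsection{Short and radial segments}
A segment $a+e^{\iu\theta}[u_1,u_2]$ is \emph{radial} if the annulus
$\{u_1/2<|t-a|<2u_2\}$ is disjoint from $\Sigma$. The next lemma is a form of
the thick--thin decomposition (cf.\ \cite{BP}).

\begin{Lem}\label{cut}
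Every compact segment $\gamma\subset\C\setminus\Sigma$ is a union of $O(m)$
short and radial segments.
\end{Lem}

\begin{proof}
Call $t$ \emph{thick} if there are $\tau,\tau'\in\Sigma$ with $|t-\tau|=r(t)$
and $r(t)/100\le|\tau-\tau'|\le100\,r(t)$. Comparison with
$\C\setminus\{\tau,\tau'\}$ shows that the disk of radius $r(t)/20$ about a
thick point has hyperbolic area at least $c$. The total area is $2\pi(m-1)$. By
Vitali's covering lemma, $O(m)$ short segments cover the thick points of
$\gamma$. What remains is $O(m)$ intervals without thick points.

Let $t_0$ belong to such an interval $\gamma'$, and let $\tau$ be a nearest
point of $\Sigma$. Let $\{R_1<|t-\tau|<R_2\}$ be the maximal annulus containing
$t_0$ and disjoint from $\Sigma$. Then $R_1<r(t_0)/100$ and $R_2>100\,r(t_0)$.
All points of the circles $|t-\tau|=10R_1$ (if $R_1>0$) and $|t-\tau|=R_2/10$
(if $R_2<\infty$) are thick. So $\gamma'$ lies between these circles, where
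$r(t)\ge0.9\,|t-\tau|$.

Let $a$ be the projection of $\tau$ to the line of $\gamma$, and put
$b=|a-\tau|+R_1$. On the part of $\gamma'$ with $|t-a|\le2b$ we have
$r(t)\ge cb$, so this part consists of $O(1)$ short segments. The rest consists
of at most two segments. They are radial, because the annulus
$\{b<|t-a|<R_2/5\}$ is disjoint from $\Sigma$.
\end{proof}

\subsection{Demonstration of Theorem~\ref{abel}}
First let $H$ be generic, and consider a radial segment. The middle circle of
its annulus has hyperbolic length at most $2\pi^2/\log(4u_2/u_1)$. By
Lemma~\ref{hodge}, the exponents of the monodromy of $V$ along this circle
satisfy
\[
 |\Im\lambda_k|\cdot\log(u_2/u_1)\le\pi/2 .
\]
The circles $|t-a|=u$, with $u$ close to $u_1$ or $u_2$, consist of $O(1)$ short
arcs. By \eqref{muprime} and Lemma~\ref{short}, the boundary terms in
Lemma~\ref{petrov} are $O(n^2B)$. So any nonzero $y\in V$ has variation
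$O(n^2B)$ along a radial segment.

Now use Lemma~\ref{cut}, and apply \eqref{rolle} at most $p$ times. For every
nonzero period $I$ and every segment $\gamma\subset\C\setminus\Sigma$ we obtain
\begin{equation}\label{segment}
 \Var_\gamma I\le C(mn^2B+p)\le Cn^8(p+n^2).
\end{equation}

Next let $H$ be any real polynomial of degree at most $n+1$. Take a period
annulus on which $I\not\equiv0$, and a compact interval of its levels. By the
implicit function theorem, the ovals persist as cycles on $\{\tilde H=t\}$, for
$t$ in a thin closed rectangle $\Pi$ around this interval and for all complex
$\tilde H$ close to $H$. The integral $\tilde I$ over these cycles is holomorphic
in $t\in\Pi$ and in $\tilde H$.

Choose $\Pi$ so that $I\ne0$ on $\partial\Pi$. Then choose a generic $\tilde H$
close to $H$ with no critical values on $\partial\Pi$. By Rouch\'e's theorem,
$I$ and $\tilde I$ have equally many zeros in $\Pi$. On each side of $\Pi$ the
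function $\tilde I$ is a period. By \eqref{segment}, $I$ has at most
$Cn^8(p+n^2)$ zeros on the chosen period annulus.

Finally we count the period annuli. The inner boundary of each contains a
critical point of $H$, since otherwise it would be an oval and the annulus would
extend past it. The connected component of the critical set through this point
meets no oval. It determines the annulus as the innermost one surrounding it. A
subset of $\R^2$ defined by equations of degree at most $n$ has at most
$n(2n-1)$ components \cite{Mil}. The total number of zeros is therefore at most
$Cn^{10}(p+n^2)\le C(n^{12}+n^9d)$.\qed

\end{document}
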